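\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\def\RR{{\mathbb{R}}}
\def\CC{{\mathbb{C}}}
\def\fg{{\mathfrak{g}}}
\def\fp{{\mathfrak{p}}}
\def\fa{{\mathfrak{a}}}
\def\cA{{\mathcal{A}}}
\numberwithin{equation}{section}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\trace}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\poly}{poly}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Question}[Thm]{Question}

\begin{document}

\title{A polynomial-time algorithm for moment polytopes of flag manifolds\\ and its applications to quantum marginal problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a compact connected subgroup of $U_N$, and let $\varDelta_\lambda$ be the moment polytope of its action on the Hermitian matrices with spectrum $\lambda$.
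We prove that exact membership in $\varDelta_\lambda$, and exact linear optimization over it, are solvable deterministically in time polynomial in the input size and $1/\delta$, where $\delta$ is the least gap between the entries of the normalized spectrum $\lambda$.
There is no assumption on the group, on its weights, or on the query point. The query may lie on the boundary of the polytope, on a wall of the Weyl chamber, or exponentially close to either.
Thus, for every $K$, almost all of these polytopes are polynomial-time solvable.
The algorithm combines second-order descent in a norm adapted to the gradient with a quantitative form of the convexity theorem.
As applications, we solve the mixed-state one-body quantum marginal problem exactly for separated global spectra and arbitrary local spectra, and we decide asymptotic positivity of the corresponding Kronecker and plethysm coefficients.
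\end{abstract}

MSC-classifications: 90C25, 53D20, 68Q25

\section{Introduction}

A moment polytope has a short description but may have exponentially many facets and vertices.
Testing membership in it in polynomial time is a principal open problem of {\em noncommutative optimization}~\cite{BFGOWW}.
The standard approach minimizes the Kempf-Ness function, which is unbounded below precisely when the query point is outside.
Hirai and Sakabe~\cite{HS} proved that gradient descent then reveals the optimal certificate of non-membership in the limit, and asked for results with explicit iteration complexity.
The difficulty is that the slope at infinity can be exponentially small. This leads to the following question:
\begin{center}
{\it Can an exponentially small violation be detected in polynomial time?}
\end{center}

We study it for the polytopes of Heckman~\cite{Heckman} and Berenstein and Sjamaar~\cite{BS}.
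Let $K\subseteq U_N$ be compact and connected, and let $\Pi$ be the orthogonal projection from Hermitian matrices to $i\,{\rm Lie}(K)$. Given $\lambda\in\RR^N$ and $P\in i\,{\rm Lie}(K)$, the problem is:
\begin{equation}\label{eqn:problem}
\mbox{decide whether some Hermitian $\rho$ satisfies}\quad \spec\rho=\lambda,\quad \Pi\rho=P.
\end{equation}
The feasible $P$ in a Weyl chamber form a convex polytope $\varDelta_\lambda$.
For a product of unitary groups acting on a tensor product, (\ref{eqn:problem}) is the {\em mixed-state quantum marginal problem}~\cite{DH,Klyachko}.

Inequalities for these polytopes are described in \cite{BS,Klyachko,Ressayre}, but the lists are exponentially long in general.
B\"urgisser, Christandl, Mulmuley, and Walter~\cite{BCMW} placed membership in Kronecker polytopes, and in other moment polytopes of representations, in NP $\cap$ coNP.
Scaling algorithms~\cite{BFGOWW18,BFGOWW}, and the recent mirror descent of Do\u{g}an, Sakabe, and Walter~\cite{DSW}, reach accuracy $\epsilon$ in time polynomial in $1/\epsilon$. An exact algorithm needs $\log(1/\epsilon)$.
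Exponentially small margins and exponentially large diameters~\cite{FR} obstruct an improvement of geodesic methods, and curvature obstructs interior-point methods~\cite{CNW}.
The exact polynomial-time algorithms that we know of use special structure, such as commutativity, a large weight margin, or the hive model for Horn's problem~\cite{KT}.

Our main result (Theorem~\ref{thm:main}) is that (\ref{eqn:problem}) is {\em decidable in deterministic time polynomial in the input size and $1/\delta$}, where $\|\lambda\|\le1$ and $\delta$ is the least gap of $\lambda$. The same holds for linear optimization over $\varDelta_\lambda$.
The hypothesis concerns the polytope only, and every query to that polytope is answered exactly.
For $\lambda$ uniform on the probability simplex, the least gap is below $\delta$ with probability at most $N^3\delta$.
So the result covers all but an inverse-polynomial fraction of the polytopes $\varDelta_\lambda$, simultaneously for all $K$.
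We do not settle the case of degenerate $\lambda$, which includes pure states, or the null-cone problem for a given vector.

The proof is organized as follows. After the preliminaries in Section~\ref{sec:prelim}, Section~\ref{sec:descent} studies a linear function of $\spec\rho$, plus a quadratic penalty, on the affine space $\{\Pi\rho=Q\}$.
This function is nonconvex, and its coefficients are exponentially large.
We measure a step $E$ by $\sum_{i,j}(1+|G_i-G_j|)|E_{ij}|^2$, where the $G_i$ are the eigenvalues of the gradient.
Theorem~\ref{thm:stationary} shows that, for $Q$ away from the walls, an approximately second-order stationary point in this norm is an approximate {\em global} minimizer. Its constants do not depend on the coefficients.
The norm is in the spirit of the absolute Hessian of the saddle-free Newton method~\cite{Dauphin}.
Proposition~\ref{prop:transport} then carries such a minimizer to an arbitrary nearby $P$ by a single translation.
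In Section~\ref{sec:applications}, we obtain exponential accuracy by repeatedly doubling the linear term, apply the ellipsoid method, and derive the consequences for quantum marginals and multiplicities.

\section{Preliminaries}\label{sec:prelim}

Matrices are complex and of size $N\ge2$. We write $\langle X,Y\rangle:=\trace X^\dagger Y$, and $\|\cdot\|$ is the associated (Frobenius) norm.
For Hermitian $\rho$, the vector $\spec\rho$ lists its eigenvalues in nonincreasing order. The map $\spec$ is $1$-Lipschitz by the Hoffman-Wielandt inequality.

\subsection{Moment polytope of a flag manifold}

Let $\fg$ be the complexified Lie algebra of $K$, let $K^{\CC}$ be the corresponding group, and let $\fp$ be the set of Hermitian matrices in $\fg$.
The orthogonal projection $\Pi$ onto $\fg$ commutes with $\dagger$, with conjugation by $K$, and with $\ad X=[X,\cdot\,]$ for $X\in\fg$. In particular,
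\begin{equation}\label{eqn:equiv}
\Pi[\rho,X]=[\Pi\rho,X]\quad(X\in\fg).
\end{equation}
We choose coordinates in which the space $\fa$ of diagonal matrices in $\fp$ is maximal abelian.
Each root has the form $Q\mapsto Q_{aa}-Q_{bb}$ on $\fa$.
Let $\fa_+$ be a closed Weyl chamber. Recall that
\begin{equation}\label{eqn:chamber}
\langle kQk^\dagger,Q'\rangle\le\langle Q,Q'\rangle\quad(Q,Q'\in\fa_+,\ k\in K).
\end{equation}
We call $Q\in\fa_+$ {\em $\gamma$-regular} if $\alpha(Q)\ge\gamma$ for all positive roots $\alpha$.
The sum $h$ of the positive coroots is $1$-regular, and $\|h\|\le N^{3/2}$, because $h$ is zero or the semisimple element of an $\mathfrak{sl}_2$-triple acting on $\CC^N$.

For $Q\in\fa_+$, define
\[
\cA(Q):=\{\rho=\rho^\dagger\mid\Pi\rho=Q\},\qquad S(Q):=\spec\cA(Q),\qquad
\varDelta_\lambda:=\{Q\in\fa_+\mid\lambda\in S(Q)\}.
\]
\begin{Thm}[Convexity theorem~\cite{BS,Heckman,Kirwan}]\label{thm:convexity}
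The set $\{(s,Q)\mid Q\in\fa_+,\ s\in S(Q)\}$ is a convex polyhedral cone.
Besides the chamber inequalities, it is defined by inequalities $\langle\eta,Q\rangle\le\sum_i\eta_{\pi(i)\pi(i)}s_i$. Here $\pi$ is a permutation, and $\eta$ is taken from generators of the cones cut out of $\fa$ by the hyperplanes $\eta_{aa}=\eta_{bb}$.
\end{Thm}
Consequently, $D(Q):={\rm dist}(\lambda,S(Q))$ is convex on $\fa_+$, and its zero set is $\varDelta_\lambda$. It is $1$-Lipschitz, since $\cA(Q')=\cA(Q)+Q'-Q$.

\paragraph{Input.}
The group is given by a rational basis of $\fa$, the list of roots, and a procedure computing $\Pi$ to $b$ bits in time polynomial in $b$ and the input size. For example, a basis of $\fg$ with entries in $\mathbb{Q}(i)$ provides all of this.
The vectors $\lambda$ and $P$ are rational and encoded in binary. Let $L\ge N$ denote the total input size.
By homogeneity we assume $\|\lambda\|\le1$. Throughout,
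\[
\delta:=\min\{1,\ \lambda_1-\lambda_2,\ \ldots,\ \lambda_{N-1}-\lambda_N\}>0.
\]

\subsection{Kempf-Ness function}

Let $B$ be Hermitian, with eigenvalues $\beta_1\ge\cdots\ge\beta_N$ and orthonormal eigenvectors $v_i$. Put $\beta_{N+1}:=0$. For $g\in GL_N$, define
\[
b_B(g):=\sum_{j=1}^N(\beta_j-\beta_{j+1})\log\|gv_1\wedge\cdots\wedge gv_j\|^2 .
\]
Let $g\star B$ be the Hermitian matrix with the same eigenvalues whose eigenvectors are the Gram-Schmidt orthonormalization of the $gv_i$.
The function $b_B$ is plurisubharmonic, left $U_N$-invariant, and convex along the curves $e^{tY}g$ with $Y=Y^\dagger$. It satisfies
\begin{equation}\label{eqn:cocycle}
b_B(g'g)=b_{g\star B}(g')+b_B(g),\qquad \frac{d}{dt}b_B(e^{tY}g)\Big|_{t=0}=2\langle Y,g\star B\rangle .
\end{equation}
If $B\in\fp$, then $K^{\CC}\star B$ is the $K$-conjugacy class of $B$, by the Iwasawa decomposition.

\begin{Lem}\label{lem:fidelity}
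If $\|B\|\le2$ and $Z=Z^\dagger$, then $\|e^Z\star B-B\|^2\le8\,(b_B(e^Z)-2b_B(e^{Z/2}))$.
\end{Lem}
\begin{proof}
Let $R_j$ and $R_j'$ be the projectors onto ${\rm span}(v_1,\ldots,v_j)$ and onto its image under $e^Z$. Let $\theta_i$ be their principal angles.
For $v=v_1\wedge\cdots\wedge v_j$ we have $\langle v,e^Zv\rangle=\|e^{Z/2}v\|^2$. Hence
\[
\log\|e^Zv\|^2-2\log\|e^{Z/2}v\|^2=-\sum_i\log\cos^2\theta_i\ge\sum_i\sin^2\theta_i=\tfrac12\|R_j'-R_j\|^2.
\]
Now apply Cauchy-Schwarz to $e^Z\star B-B=\sum_{j<N}(\beta_j-\beta_{j+1})(R_j'-R_j)$, using $\beta_1-\beta_N\le4$.
\end{proof}

We also use the {\em minimum principle} of Kiselman~\cite{Kiselman} and Loeb~\cite{Loeb}: if $\varphi(g,\zeta)$ is smooth and plurisubharmonic on $K^{\CC}\times\CC$, and is left $K$-invariant, then $\inf_g\varphi(g,\zeta)$ is subharmonic or identically $-\infty$.\footnote{For our functions, which are geodesically convex in $g$, the argument is short. Add $\epsilon(\|g\|^2+\|g^{-1}\|^2)$. Modulo $K$, the minimizer is then unique and nondegenerate. Near $\zeta=0$ it is $e^{Y(\zeta)}g_0$, where $Y(\zeta)=\zeta Z+\bar\zeta Z^\dagger+O(|\zeta|^2)$ and $Z\in\fg$. So the minimum agrees with the subharmonic function $\varphi(e^{2\zeta Z}g_0,\zeta)$ up to $O(|\zeta|^4)$, and has nonnegative Laplacian. The same holds at every point. Let $\epsilon\downarrow0$.}

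\section{Descent in a gradient-adapted norm}\label{sec:descent}

Put $A:=(100/\delta)^2$. In this section, we fix a $\gamma$-regular $Q$ with $0<\gamma\le1$, and consider
\begin{equation}\label{eqn:f}
f(\rho):=\langle c,\spec\rho\rangle+c_0+A\|\spec\rho-\lambda\|^2 ,
\end{equation}
where $c\in\RR^N$ and $c_0\in\RR$ are arbitrary.
The symbol $M_0$ denotes a sufficiently large polynomial in $N$ and $1/\delta$, and $M$ denotes one in $N$, $1/\delta$, and $1/\gamma$.
They may change from line to line, but they {\em never depend on $c$}, on $K$, or on the parameters $\epsilon$ and $t$ below.

Fix $\rho\in\cA(Q)$ whose spectrum $s$ satisfies
\begin{equation}\label{eqn:near}
\|s-\lambda\|\le\delta/4 .
\end{equation}
Then $\|Q\|\le\|\rho\|\le2$, and the gaps of $s$ are at least $\delta/2$.
Matrix entries $X_{ij}$ and the diagonal part $\diag X$ refer in this section to an ordered orthonormal eigenbasis of $\rho$.
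The gradient of $f$ at $\rho$ is the diagonal matrix $G$ with entries $G_i:=c_i+2A(s_i-\lambda_i)$. Define a norm, its dual, and a quadratic form by
\begin{gather*}
|X|^2:=\sum_{i,j}(1+|G_i-G_j|)|X_{ij}|^2,\qquad |X|_*^2:=\sum_{i,j}\frac{|X_{ij}|^2}{1+|G_i-G_j|},\\
q(E):=\sum_{i<j}\frac{G_i-G_j}{s_i-s_j}|E_{ij}|^2+A\|\diag E\|^2 .
\end{gather*}
Clearly $\pm q(E)\le M_0|E|^2$. The weights $w_{ij}:=(1+|G_i-G_j|)^{1/2}$ satisfy $w_{ik}\le w_{ij}+w_{jk}$, and therefore
\begin{equation}\label{eqn:product}
|XY|\le|X|\,\|Y\|+\|X\|\,|Y| .
\end{equation}
We call $\rho$ {\em $\epsilon$-stationary} if
\begin{equation}\label{eqn:stationary}
\pm\langle G,E\rangle\le\epsilon|E|,\qquad q(E)\ge-\epsilon|E|^2\qquad(E=E^\dagger\in\fg^\perp).
\end{equation}

\begin{Thm}\label{thm:stationary}
There is $\epsilon=1/\poly(N,1/\delta,1/\gamma)$ such that, if $\rho$ is $\epsilon$-stationary, then $f(\rho)\le f(\rho')+1/4$ for every $\rho'\in\cA(Q)$ with $\|\rho'\|\le2$.
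\end{Thm}
The proof has three ingredients: a Taylor expansion, a quantitative convexity theorem, and coercivity of $q$.

\subsection{Taylor expansion}

\begin{Lem}\label{lem:taylor}
For Hermitian $E$ with $\|E\|\le\delta/20$, the value $f(\rho+E)$ differs from $f(\rho)+\langle G,E\rangle+q(E)$ by at most $M_0\|E\|\,|E|^2$.
\end{Lem}
\begin{proof}
On the complex ball $\|E\|<\delta/5$, the eigenvalue $s_i(E)$ of $\rho+E$ within $\delta/5$ of $s_i$ is simple and holomorphic in $E$.
For an index set $I$, put $\varphi_I(E):=\sum_{i\in I}(s_i(E)-s_i-E_{ii})$. Its modulus is at most $N\delta$.
Write $E=E'+E_I$, where $E'$ is block-diagonal and $E_I$ is block-off-diagonal for the partition $(I,I^c)$.
The function $\zeta\mapsto\varphi_I(E'+\zeta E_I)$ is even, by conjugation with a diagonal sign matrix, and vanishes at $0$.
The Schwarz lemma bounds the modulus of $\varphi_I(E)$ by $100N\|E_I\|^2/\delta$ for $\|E\|\le\delta/10$.
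Applying it again, to $\zeta\mapsto\varphi_I(\zeta E)/\zeta^2$, shows that $\varphi_I(E)$ differs from its quadratic term
\[
\sum_{i\in I,\,j\notin I}\frac{|E_{ij}|^2}{s_i-s_j}
\]
by at most $M_0\|E\|\,\|E_I\|^2$.

Integrate this over $I=\{i\mid G_i>u\}$, $u\in\RR$. The integral of $\|E_I\|^2$ is at most $|E|^2$, so we obtain the required expansion of $\sum_iG_i(s_i(E)-s_i)$.
The remaining term of $f(\rho+E)-f(\rho)$ is $A\sum_i(s_i(E)-s_i)^2$. By the case $I=\{i\}$, it is within $M_0\|E\|^3$ of $A\|\diag E\|^2$.
\end{proof}

\begin{Cor}\label{cor:step}
Let $\epsilon\le1$. If $\rho$ is not $\epsilon$-stationary, a step within $\cA(Q)$ decreases $f$ by at least $\epsilon^3/M_0$.
\end{Cor}
\begin{proof}
Take $E$ violating (\ref{eqn:stationary}). Choose its sign so that $\langle G,E\rangle\le0$, and scale it to $|E|=\epsilon/(4M_0)$. By Lemma~\ref{lem:taylor}, $f$ decreases by at least $\epsilon|E|^2/2$.
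\end{proof}

\subsection{Quantitative convexity theorem}

Theorem~\ref{thm:convexity} says that a segment in $S(Q)$ is realized by matrices in $\cA(Q)$. We show that its initial part is realized near any prescribed matrix.

\begin{Prop}\label{prop:open}
Let $\rho'\in\cA(Q)$ have spectrum $s'$ and $\|\rho'\|\le2$. For $0<t\le1/M$, there is a Hermitian $E\in\fg^\perp$ with
\[
\spec(\rho+E)=(1-t)s+ts',\qquad \|E\|^2\le Mt\log(2/t),\qquad [\rho,E]\perp\fa .
\]
\end{Prop}
\begin{proof}
Let $\rho_t$ be the matrix with the ordered eigenbasis of $\rho$ and spectrum $(1-t)s+ts'$. Write $\rho'=e^{iY}\rho_1e^{-iY}$ with $Y=Y^\dagger$ and $\|Y\|\le\pi\sqrt N$. For $\zeta\in\CC$ and $0\le t\le1$, define
\[
u_t(\zeta):=\inf_{g\in K^{\CC}}\ b_{\rho_t}(ge^{i\zeta Y})+b_{-Q}(g).
\]
By (\ref{eqn:cocycle}) and $\Pi\rho=\Pi\rho'=Q$, the identity is a critical point, hence a minimizer, in the definitions of $u_0(0)$ and $u_1(1)$. So $u_0(0)=u_1(1)=0$.
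The functions $u_0,u_1$ are subharmonic by the minimum principle. Taking $g=I$ gives $u_1(\zeta)\le C|\zeta|$, where $C:=4\pi\sqrt N$.

The mean of $u_0$ on the circle $|\zeta|=t$ is nonnegative. The mean of $u_1$ there is at least $-O(C\log(2/t))$.
To see this, apply the Riesz representation to $2C-u_1$, which is nonnegative and superharmonic on $|\zeta|<2$, and has value $2C$ at $1$.
Harnack's inequality controls its harmonic part. The Green function with pole $a$ has mean $\log(2/\max\{t,|a|\})$ on the circle, and its value at $1$ is at least an absolute constant times $2-|a|$.

Since $b_{\rho_t}$ is affine in $t$, we have $u_t\ge(1-t)u_0+tu_1$. Thus some $\zeta$ with $|\zeta|=t$ has $u_t(\zeta)\ge-Mt\log(2/t)$.
Put $\hat\rho:=e^{i\zeta Y}\star\rho_t$. By (\ref{eqn:cocycle}) and Lemma~\ref{lem:fidelity}, $\|\hat\rho-\rho\|^2\le Mt$, and
\[
F:=b_{\hat\rho}+b_{-Q}\ \ge\ -\kappa\quad\mbox{on }K^{\CC},\qquad\kappa:=Mt\log(2/t).
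\]
Follow the gradient flow of $F$ on $K\backslash K^{\CC}$ from the identity. Along it $F\le0$, and the gradient norm tends to zero, because it is nonincreasing and $F$ is bounded below; see \cite[Section 3.1]{HS}.
For each point $e^Z$ $(Z\in\fp)$ of the flow, Lemma~\ref{lem:fidelity} gives
\[
\|e^Z\star\hat\rho-\hat\rho\|^2+\|e^Z\star(-Q)+Q\|^2\le8\,(F(e^Z)-2F(e^{Z/2}))\le16\kappa .
\]
An accumulation point yields $\rho''$ with the spectrum of $\rho_t$, such that $Q'':=\Pi\rho''$ is $K$-conjugate to $Q$ and $\|\rho''-\rho\|^2\le Mt\log(2/t)$.

For small $t$ we have $\|Q''-Q\|\le\gamma/4$. Then some $k\in K$ with $\|k-I\|\le2\|Q''-Q\|/\gamma$ conjugates $Q''$ to $Q$.
Indeed, keep $Q(u):=k(u)(Q+u(Q''-Q))k(u)^\dagger$ in $\fa$ for $0\le u\le1$, by choosing $\dot kk^{-1}$ to cancel the component of $k(Q''-Q)k^\dagger$ orthogonal to $\fa$.
Then $\|\dot Q(u)\|\le\|Q''-Q\|$, so $Q(u)$ remains $(\gamma/2)$-regular. This bounds $\|\dot k\|$ and forces $Q(1)=Q$.

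Finally, among the conjugates of $k\rho''k^\dagger$ by the torus $\exp i\fa$, all of which lie in $\cA(Q)$, let $\rho+E$ be nearest to $\rho$. The first-order condition is $[\rho,E]\perp\fa$.
\end{proof}

\subsection{Coercivity at a stationary point}

Suppose that $\rho$ is $\epsilon$-stationary, with $\epsilon\le1$. By the Hahn-Banach theorem, the first condition of (\ref{eqn:stationary}) gives
\begin{equation}\label{eqn:multiplier}
G=\xi+e,\qquad\xi\in\fp,\qquad|e|_*\le\epsilon .
\end{equation}
The operator $\ad\xi$ is self-adjoint and commutes with $\Pi$. Define
\[
|X|_\xi^2:=\langle X,(1+|\ad\xi|)X\rangle,\qquad \tau_\theta X:=\exp(i\theta\xi)X\exp(-i\theta\xi),\qquad
\nu(X):=\sup_{\theta>0}\frac{\|\tau_\theta X-X\|}{\sqrt\theta}.
\]
Looking at the entries in an eigenbasis of $\xi$, we see that
\begin{equation}\label{eqn:holder}
\tfrac12\nu(X)^2\le\langle X,|\ad\xi|X\rangle\le N^2\nu(X)^2 .
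\end{equation}
Also $\nu(\Pi X)\le\nu(X)$ and $\nu(XY)\le\nu(X)\|Y\|+\|X\|\nu(Y)$.

\begin{Lem}\label{lem:compare}
The norms $|\cdot|$ and $|\cdot|_\xi$ differ by a factor of at most $9N^4$.
\end{Lem}
\begin{proof}
Let $u$ be a unit eigenvector of $\xi$ with eigenvalue $\beta$, and put $a_i:=(1+|G_i-\beta|)^{1/2}$. Then $|e_{ij}|\le w_{ij}\le a_i+a_j$.
Choose $i$ maximizing $a_i|u_i|$. From $(G-\beta)u=eu$,
\[
(a_i^2-1)|u_i|\le\sum_j(a_i+a_j)|u_j|\le2Na_i .
\]
Hence $a_j|u_j|\le3N$ for every $j$.
For another such eigenpair $(u',\beta')$, with weights $a_j'$, we have $(1+|\beta-\beta'|)^{1/2}\le a_iw_{ij}a_j'$.
So each weighted entry of $X$ in the eigenbasis of $\xi$ is at most $9N^2\sum_{i,j}w_{ij}|X_{ij}|\le9N^3|X|$. The opposite bound is symmetric.
\end{proof}
In particular, $\Pi$ and $\sgn(\ad\xi)$ have norm at most $M_0$ for $|\cdot|$, and $\nu(X)\le M_0\|X\|$ for every diagonal $X$.

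\begin{Prop}\label{prop:coercive}
Suppose $\epsilon\le1/M$. If $E\in\fg^\perp$ is Hermitian and $[\rho,E]\perp\fa$, then
\[
q(E)\ge|E|^2/M-M\|E\|^2 .
\]
\end{Prop}
\begin{proof}
We begin with an unweighted estimate. For all $W\in\fg^\perp$ and $X,Y\in\fg$,
\begin{equation}\label{eqn:apriori}
\|W\|\le M\omega,\qquad \omega:=\|W-[\rho,X]\|+\|\diag X\|+\|\Pi[\rho,W]-[Q,Y]\| .
\end{equation}
By (\ref{eqn:equiv}), $\|[Q,X]\|\le\omega$. Hence $X$ is within $\omega/\gamma$ of its projection $X_0$ onto $\fa\otimes\CC$.
The gaps of $\rho$ give $\|X\|\le M(\omega+\|W\|)$.
Since $[Q,Y]\perp X_0$, we have $\langle W,[\rho,X_0]\rangle=\langle\Pi[\rho,W]-[Q,Y],X_0\rangle$. Therefore
$\|W\|^2\le M\omega\|W\|+\omega\|X\|\le M\omega(\omega+\|W\|)$, which proves (\ref{eqn:apriori}).

Define the anti-Hermitian matrix $R$ by $R_{ij}:=E_{ij}/(s_i-s_j)$ for $i\ne j$, and $R_{ii}:=0$. Put $X:=\Pi R$ and $\phi:=R-X$. Then
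\[
E-[\rho,X]=\diag E+[\rho,\phi].
\]
Since $[\rho,E]\perp\fa$ and $Q$ is $\gamma$-regular, there is $Y\in\fg$ with $\Pi[\rho,E]=[Q,Y]$ and $\|Y\|\le M\|E\|$. The same bound holds for $\|X\|$ and $\|\phi\|$.
Apply (\ref{eqn:apriori}) to $(\partial E,\partial X,\partial Y)$, where $\partial:=\tau_\theta-1$. With $I_i$ denoting the $i$-th diagonal matrix unit, the three terms are
\begin{align*}
\partial E-[\rho,\partial X]&=\partial(\diag E+[\rho,\phi])+[\partial\rho,\tau_\theta X],\\
(\partial X)_{ii}&=\langle(\tau_{-\theta}-1)I_i,X\rangle,\\
\Pi[\rho,\partial E]-[Q,\partial Y]&=-\Pi[\partial\rho,\tau_\theta E]+[\partial Q,\tau_\theta Y].
\end{align*}
As $\nu(Q)\le\nu(\rho)\le M$ and $\nu(I_i)\le M$, each is at most $M\sqrt\theta\,(\nu(\phi)+\|E\|)$ in norm. By (\ref{eqn:holder}) and Lemma~\ref{lem:compare},
\begin{equation}\label{eqn:elliptic}
|E|\le M(\nu(\phi)+\|E\|).
\end{equation}

Now test against $E':=\sgn(\ad\xi)\phi$. This matrix is Hermitian, belongs to $\fg^\perp$, and satisfies $\|E'\|\le M\|E\|$ and $|E'|\le M|E|$.
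The bilinear form of $q$ gives
\[
q(E',E)=\tfrac12\langle E',[\xi,R]\rangle+\tfrac12\langle E',[e,R]\rangle+A\langle\diag E',\diag E\rangle .
\]
The first term equals $\frac12\langle\phi,|\ad\xi|\phi\rangle\ge\nu(\phi)^2/4$. The other two are at most $M\|E\|\,|E|$ in modulus, by (\ref{eqn:product}) and (\ref{eqn:multiplier}).
With (\ref{eqn:elliptic}) and the AM-GM inequality, we get $q(E',E)\ge|E|^2/M-M\|E\|^2$.
Stationarity applied to $E-uE'$ gives
\[
q(E)\ge2u\,q(E',E)-M(u^2+\epsilon)|E|^2\qquad(0<u\le1).
\]
Choose first $u$ and then $\epsilon$ to be sufficiently small inverse polynomials.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stationary}]
Suppose that $f(\rho)-f(\rho')>1/4$. Take $E$ from Proposition~\ref{prop:open}, and let $x:=(Mt\log(2/t))^{1/2}$ be its bound on $\|E\|$.
Since $f$ is a convex function of the spectrum, Lemma~\ref{lem:taylor} gives
\begin{equation}\label{eqn:decrease}
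-t/4\ \ge\ f(\rho+E)-f(\rho)\ \ge\ -\epsilon|E|+q(E)-M_0x|E|^2 .
\end{equation}
Suppose that $t$ is a sufficiently small inverse polynomial and $\epsilon\le x$. Then Proposition~\ref{prop:coercive} absorbs the last term, and (\ref{eqn:decrease}) implies $|E|\le Mx$.
Using now $q(E)\ge-\epsilon|E|^2$ in (\ref{eqn:decrease}), we obtain
\[
t/4\le M\epsilon+M(t\log(2/t))^{3/2}.
\]
This is false for a suitable inverse polynomial $t$, followed by a suitable inverse polynomial $\epsilon$.
\end{proof}

\subsection{Passing to the walls of the chamber}

Theorem~\ref{thm:stationary} requires regularity, whereas a query $P\in\fa_+$ is arbitrary. We work at $Q=P+\gamma h$ and translate back.
The translation can change $f$ by an exponentially large amount, but it turns out to preserve near-optimality. Put
\[
m(Q'):=\min_{\cA(Q')}f\qquad(Q'\in\fa_+).
\]
This function is convex by Theorem~\ref{thm:convexity}.

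\begin{Prop}\label{prop:transport}
There are $\gamma,\epsilon=1/\poly(N,1/\delta)$, with $\sqrt A\,\gamma\|h\|\le1/10$, for which Theorem~\ref{thm:stationary} and the following statement hold.
Let $P\in\fa_+$ and $Q=P+\gamma h$. If $\rho$ is $\epsilon$-stationary and $f(\rho)\le m(Q)+1/4$, then
\[
f(\rho-\gamma h)\le m(P)+1 .
\]
\end{Prop}
\begin{proof}
Since $G$ commutes with $\rho$, we have $[\xi,\rho]=[\rho,e]$, whose dual norm is at most $4\epsilon$. Hence
\[
\nu(\rho)^2\le2\langle\sgn(\ad\xi)\rho,[\xi,\rho]\rangle\le M_0\epsilon .
\]
By (\ref{eqn:chamber}), $\langle\tau_\theta P-P,\tau_\theta h-h\rangle\ge0$. Therefore $\nu(\gamma h)\le\nu(Q)\le\nu(\rho)$, and so $|\gamma h|^2\le M_0(\gamma^2+\epsilon)$.
Lemma~\ref{lem:taylor} now gives
\[
f(\rho+\gamma h)+f(\rho-\gamma h)-2f(\rho)\le M_0(\gamma^2+\epsilon).
\]
The constant $M_0$ does not depend on $\gamma$. So we can choose first $\gamma$ and then $\epsilon$ to make the right-hand side at most $1/2$. By convexity of $m$,
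\[
f(\rho-\gamma h)\le2m(P+\gamma h)+1-m(P+2\gamma h)\le m(P)+1.\qedhere
\]
\end{proof}

\section{Application}\label{sec:applications}

\subsection{Moment-polytope membership}

\begin{Thm}\label{thm:main}
The following can be done deterministically in $\poly(L,1/\delta)$ bit operations.
\begin{itemize}
\item[(1)] Given rational $P\in\fa_+$, decide whether $P\in\varDelta_\lambda$.
\item[(2)] Given a rational linear function, find a point maximizing it over $\varDelta_\lambda$.
\end{itemize}
\end{Thm}
We may assume $\|P\|\le2$, since otherwise $D(P)\ge1$. Fix $\gamma,\epsilon$ as in Proposition~\ref{prop:transport}.
By {\em descent} we mean repeating the step of Corollary~\ref{cor:step} until an $\epsilon$-stationary point is reached.
The algorithm rests on the following oracle.

\begin{Prop}\label{prop:oracle}
Let $H\in\mathbb{Q}^N$ with $\|H\|\le1$, and let $0\le r\le\delta/1000$ and $0<\eta<1$ be rational.
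In time polynomial in $L$, $1/\delta$, and the bit sizes of $H,r,\eta$, we can either correctly assert $D(P)>r$, or find $\rho^-\in\cA(P)$ whose spectrum $s^-$ satisfies
\[
\langle H,s^--\lambda\rangle\le r+\eta,\qquad\|s^--\lambda\|\le1 .
\]
\end{Prop}
\begin{proof}
{\em Initialization.}
Let $\rho_*$ be the diagonal matrix, in the standard basis, carrying the entries of $\lambda$ in the same order as those of $h$. It maximizes $\langle h,\cdot\rangle$ among the matrices with spectrum $\lambda$.
Hence $P_*:=\Pi\rho_*$ lies in $\fa_+$, and $D(P_*)=0$.
Move $Q$ along the segment from $P_*+\gamma h$ to $P+\gamma h$ in $\lceil3\sqrt A\rceil$ equal steps, starting from $\rho=\rho_*+\gamma h$.
At each step, add the increment of $Q$ to $\rho$, and run descent for $f=A\|\spec\rho-\lambda\|^2$.

If $f\le1/2$ before a step, then $f\le3$ during its descent, so (\ref{eqn:near}) holds and the descent has polynomial length.
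If $D(P)\le r$, convexity of $D$ gives $m(Q)\le A(r+\gamma\|h\|)^2\le1/25$. Then Theorem~\ref{thm:stationary} shows that the descent ends with $f<1/3$.
So we assert $D(P)>r$ whenever it ends with $f>1/2$.
Otherwise we arrive at $Q=P+\gamma h$ with $A\|\spec\rho-\lambda\|^2\le1/2$.

\smallskip
{\em Doubling.}
Keep this $Q$. For $\sigma=1,1/2,1/4,\ldots$, put
\[
f_\sigma(\rho):=\frac{\langle H,\spec\rho-\lambda\rangle-r}{\sigma}+A\|\spec\rho-\lambda\|^2,
\]
and let $m_\sigma$ be the corresponding minimum function. We maintain $\rho\in\cA(Q)$ with
\begin{equation}\label{eqn:invariant}
f_\sigma(\rho)\le m_\sigma(Q)+1,\qquad\sqrt A\,\|\spec\rho-\lambda\|\le3 .
\end{equation}
The initial point satisfies this for $\sigma=1$, as $m_1(Q)\ge-r-1/(4A)$.

Suppose that $\rho$ satisfies (\ref{eqn:invariant}) for $2\sigma$, and run descent for $f_\sigma$.
Let $s^*$ be the optimal spectrum for $f_{2\sigma}$. Since $S(Q)$ is convex, $f_{2\sigma}(\rho')\ge m_{2\sigma}(Q)+A\|\spec\rho'-s^*\|^2$ on $\cA(Q)$. In particular, $\sqrt A\,\|s^*-\lambda\|\le4$.
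For $\rho'\in\cA(Q)$ and $x:=\sqrt A\,\|\spec\rho'-\lambda\|$, the identity $f_\sigma(\rho')=2f_{2\sigma}(\rho')-x^2$ gives
\[
f_\sigma(\rho')-f_\sigma(\rho)\ge2\max\{x-4,0\}^2-x^2-2 .
\]
Thus the sublevel set of $\rho$ has $x\le14$, and $f_\sigma$ varies by at most $200$ on it.
It follows that (\ref{eqn:near}) holds for all iterates and all minimizers, and that the descent stops after $\poly(N,1/\delta)$ steps.
By Theorem~\ref{thm:stationary}, its last point, again called $\rho$, has $f_\sigma(\rho)\le m_\sigma(Q)+1/4$.

Put $\rho^-:=\rho-\gamma h\in\cA(P)$. If $\langle H,s^--\lambda\rangle\le r+\eta$, return $\rho^-$.
If $f_\sigma(\rho^-)>2$, assert $D(P)>r$. This is correct, because $D(P)\le r$ implies $m_\sigma(P)\le Ar^2\le1/100$, and Proposition~\ref{prop:transport} applies.
In the remaining case, $A\|s^--\lambda\|^2\le2$ and $\eta<2\sigma$.
The first inequality restores (\ref{eqn:invariant}). The second bounds the number of rounds by $O(\log(2/\eta))$.

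\smallskip
{\em Precision.}
Store each iterate as $Q+(1-\Pi)Z$ with $Z$ a Hermitian matrix over $\mathbb{Q}(i)$, rounding $Z$ to $b$ bits after each step.
Under (\ref{eqn:near}) the eigenvalues are separated. So $f_\sigma$, $G$, and the forms $|\cdot|^2$ and $q$, written in the standard basis, are Lipschitz in $\rho$ with constant $\poly(N,1/\delta,1/\sigma)$.
Linear algebra at precision $b=O(\log(N/(\delta\eta)))$ therefore either certifies $\epsilon$-stationarity or finds a direction violating $(\epsilon/2)$-stationarity. Rounding loses at most half of the resulting decrease.
The rejection tests have constant slack, and the return test may be carried out with any threshold between $\eta/2$ and $\eta$.
Each estimate concerns only the current iterate, so rounding errors do not accumulate.
\end{proof}

\begin{Lem}\label{lem:gap}
Either $D(P)=0$ or $D(P)\ge2^{-\poly(L)}$.
\end{Lem}
\begin{proof}
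We may assume $D(P)<\delta/4$. Let $\rho\in\cA(P)$ attain this distance, with spectrum $s$ and eigenvectors $v_i$.
The first-order condition says that $\xi:=\sum_i(s_i-\lambda_i)v_iv_i^\dagger$ belongs to $\fp$. By (\ref{eqn:equiv}), it commutes with $P$.
After conjugation by $K$, both lie in $\fa$, and $P$ is replaced by a matrix $P'$ with permuted diagonal entries.
Write $\xi_{aa}=s_{\pi(a)}-\lambda_{\pi(a)}$, and let $\Lambda$ be the diagonal matrix with entries $\lambda_{\pi(a)}$.

Let $\mathfrak b\subseteq\fa$ be the rational subspace defined by the equalities $\eta_{aa}=\eta_{bb}$ that $\xi$ satisfies.
Each $\eta\in\mathfrak b$ is a function of $\xi$, so $\langle\eta,P'\rangle=\langle\eta,\rho\rangle=\langle\eta,\xi+\Lambda\rangle$.
Thus $\xi$ is the orthogonal projection of $P'-\Lambda$ onto $\mathfrak b$. It is rational of polynomial bit size, and $D(P)=\|\xi\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
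We first distinguish $D(P)\le r$ from $D(P)\ge r+4\eta$, for $r,\eta\le\delta/1000$.
Run the ellipsoid method~\cite{GLS} for $H$ in the unit ball of $\RR^N$. At each query, call Proposition~\ref{prop:oracle}.
If it asserts $D(P)>r$, stop. Otherwise keep the half-space $\{H'\mid\langle H'-H,s^--\lambda\rangle\ge0\}$.

Suppose that $D(P)\ge r+4\eta$. There is a unit vector $H^*$ with $\langle H^*,s-\lambda\rangle\ge r+4\eta$ on $S(P)$.
Every $H'$ within distance $\eta$ of $(1-\eta)H^*$ satisfies $\langle H',s^--\lambda\rangle\ge r+2\eta$.
So this ball survives every cut, with slack $\eta$ for rounding $s^-$.
By the volume bound, the assertion $D(P)>r$ must occur within $\poly(N,\log(1/\eta))$ queries. If $D(P)\le r$, it never occurs.

(1). Take $r=0$, and take $4\eta$ below the bound of Lemma~\ref{lem:gap}.

(2). For $r>0$, the convex body $B_r:=\{P\in\fa_+\mid D(P)\le r\}$ has norm at most $2$, and contains an explicit ball of radius $r/\poly(N)$ near $P_*$.
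Since $D$ is convex and $D(P_*)=0$, the test above is a weak membership oracle for $B_r$.
By \cite[Section 4.3]{GLS}, a linear function can be maximized over $B_r$ to any accuracy $\eta$, in time polynomial in $L$, $1/\delta$, and $\log(1/(r\eta))$.
The inequalities of Theorem~\ref{thm:convexity} have polynomial bit size. Hence so do the vertices of $\varDelta_\lambda$, and Hoffman's error bound puts $B_r\supseteq\varDelta_\lambda$ within distance $2^{\poly(L)}r$ of $\varDelta_\lambda$.
Perturb the objective lexicographically to make the optimal vertex unique, and take $r,\eta=2^{-\poly(L)}$ sufficiently small. Continued fractions then recover that vertex; see \cite[Chapter 6]{GLS}.
\end{proof}

\subsection{Quantum marginals and multiplicities}

Let $U_{n_1}\times\cdots\times U_{n_k}$ act on $\CC^{n_1}\otimes\cdots\otimes\CC^{n_k}=\CC^N$, and let $K$ be its image. For a density matrix $\rho$ with marginals $\rho_i$,
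\[
\Pi\rho=\frac1NI+\sum_{i=1}^k\frac{n_i}{N}\Big(\rho_i-\frac1{n_i}I\Big)\otimes I ,
\]
where the $i$-th summand acts on the $i$-th factor.
For $U_n$ acting on $\bigwedge^k\CC^n$ or ${\rm Sym}^k\CC^n$, the one-body density matrix likewise determines $\Pi\rho$, and is determined by it. In these cases the entries of $\Pi$ are explicit square roots of rational numbers up to sign. Theorem~\ref{thm:main} gives:

\begin{Cor}\label{cor:marginal}
Consider any number of distinguishable particles, fermions, or bosons.
Given a rational global spectrum with gaps at least $\delta$, and arbitrary rational one-body spectra, we can decide in time $\poly(L,1/\delta)$ whether some density matrix has exactly these spectra.
\end{Cor}
Maximally mixed marginals are allowed. So the corollary decides, for example, whether a separated spectrum is that of the normalized Choi matrix of a unital quantum channel.

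Suppose next that $\lambda$ and $\alpha$ are highest weights of $U_N$ and $K$, with $\alpha$ regarded as a point of $\fa_+$ through the inner product.
Then $\alpha\in\varDelta_\lambda$ if and only if, for some $\ell\ge1$, the irreducible representation $V^K_{\ell\alpha}$ occurs in $V^{U_N}_{\ell\lambda}$~\cite{BS}.
If $\lambda$ is a partition with $N$ distinct entries and size $d$, then $\lambda/d$ has gaps at least $1/d$.

\begin{Cor}
Let $\lambda_1>\cdots>\lambda_N\ge0$ be integers given in unary. For every $K$ and $\alpha$, we can decide in polynomial time whether $V^K_{\ell\alpha}$ occurs in $V^{U_N}_{\ell\lambda}$ for some $\ell\ge1$.
This includes asymptotic positivity of the Kronecker coefficients $g(\alpha,\beta,\lambda)$, where $N=ab$ and $\alpha,\beta$ are arbitrary partitions with at most $a,b$ parts. It also includes the plethysm coefficients of $S_\lambda({\rm Sym}^k\CC^n)$, where $N=\dim{\rm Sym}^k\CC^n$.
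\end{Cor}

Proposition~\ref{prop:transport} removes every assumption on $P$, but its proof uses the gaps of $\lambda$. We do not know how to dispense with them.
\begin{Question}
Does Theorem~\ref{thm:main} hold with $\log(1/\delta)$ in place of $1/\delta$?
\end{Question}

\end{document}
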